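# Small-bias sets for all finite abelian groups, within a quasi-polylogarithmic factor of the Alon–Roichman bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite abelian group $G$ we construct, deterministically and in time $\mathrm{poly}(\log|G|,1/\varepsilon)$, an $\varepsilon$-biased multiset of size
$$\frac{\log|G|}{\varepsilon^2}\cdot 2^{O((\log\log(1/\varepsilon))^4)}.$$
The dependence on $G$ is optimal, which answers a question of Jalan and Moshkovitz. The dependence on $\varepsilon$ is new even for $G=\mathbb F_2^k$. There, the best known overhead for constructions of size linear in $k$ was $2^{\tilde O(\sqrt{\log(1/\varepsilon)})}$. Our amplification step works for unitary matrices, so it applies to Cayley graphs of all finite groups.

## 1. Introduction

Logarithms are base 2, and $0<\varepsilon\le 1/4$ throughout. The *bias* of a multiset $S$ in a finite abelian group $G$ is the maximum of $|\mathbb E_{x\in S}\chi(x)|$ over nontrivial characters $\chi$. We call $S$ *$\varepsilon$-biased* if its bias is at most $\varepsilon$. For symmetric $S$, this says that $\mathrm{Cay}(G,S)$ has two-sided spectral gap at least $1-\varepsilon$.

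Alon and Roichman [AR] showed that $O(\log|G|/\varepsilon^2)$ random elements suffice. In the other direction, any fixed bias below 1 requires $\Omega(\log|G|)$ elements [AR]. For $G=\mathbb F_2^k$ with $k$ large, $\Omega(k/(\varepsilon^2\log(1/\varepsilon)))$ elements are needed [AGHP].

### 1.1 Previous explicit constructions

Write $\mathcal L=\log(1/\varepsilon)$.

| Source | Group | Size |
|---|---|---|
| Alon, Goldreich, Håstad, Peralta [AGHP] | $\mathbb F_2^k$ | $O(k^2\varepsilon^{-2})$ |
| Ta-Shma [TS] | $\mathbb F_2^k$ | $k\,\varepsilon^{-2}\,2^{\tilde O(\mathcal L^{2/3})}$ |
| Jalan, Moshkovitz [JM] | $G^n$ | $n(\log\lvert G\rvert)^{O(1)}\varepsilon^{-2}\,2^{\tilde O(\mathcal L^{2/3})}$ |
| Cohen, Cohen [CC] | $\mathbb F_2^k$ | $k\,\varepsilon^{-2}\,2^{\tilde O(\mathcal L^{1/2})}$ |
| **This paper** | $G^n$ | $n\log\lvert G\rvert\cdot\varepsilon^{-2}\,2^{O(\log^4\mathcal L)}$ |

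Hsieh, Mohanty and Zhang [HMZ] gave a simpler construction of size $k/\varepsilon^{2+o(1)}$, with a larger overhead than [TS, CC]. Jeronimo, Mittal, Roy and Wigderson [JMRW] extended Ta-Shma's amplification to operators. In any finite group, they turn a constant-bias set $S$ into an $\varepsilon$-biased one of size $O(|S|/\varepsilon^{2+o(1)})$.

Jalan and Moshkovitz asked for constant-bias sets of size $O(n\log|G|)$ in $G^n$. For $\mathbb Z_N$ with $N$ prime, Ajtai, Iwaniec, Komlós, Pintz and Szemerédi [AIKPS] obtained size $\log N\cdot(\log^*N)^{O(\log^*N)}$. Other trade-offs for this group appear in [BDFKK].

### 1.2 New results

An abelian group is given as $\mathbb Z_{N_1}\times\dots\times\mathbb Z_{N_k}$, with the $N_i$ written in binary. Their factorizations are not needed. We assume $|G|\ge2$.

**Theorem 1.** A deterministic algorithm, given a finite abelian group $G$ and $\varepsilon$, outputs in time $\mathrm{poly}(\log|G|,1/\varepsilon)$ a symmetric $\varepsilon$-biased multiset in $G$ of size at most
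$$\frac{\log|G|}{\varepsilon^2}\cdot2^{C(\log\log(1/\varepsilon))^4},$$
where $C$ is an absolute constant.

Applying this to $G^n$ gives the last row of the table. Theorem 1 combines two independent results. For matrices $f_1,\dots,f_n$ and a word $w=w_1\cdots w_t$ over $[n]$, put $f_w=f_{w_1}\cdots f_{w_t}$. The norm on matrices is the operator norm.

**Theorem 2 (amplification).** Fix $\beta<1$. A deterministic algorithm, given $n$ and $\varepsilon$, outputs in time $\mathrm{poly}(n/\varepsilon)$ a multiset $W$ of words over $[n]$ with
$$|W|\le n\,\varepsilon^{-2}\,2^{O_\beta((\log\log(1/\varepsilon))^4)}$$
and the following property. For all unitary matrices $f_1,\dots,f_n$ of any common dimension,
$$\|\mathbb E_{i\in[n]}f_i\|\le\beta\quad\Longrightarrow\quad\|\mathbb E_{w\in W}f_w\|\le\varepsilon .$$
Each word has length $O_\beta(\log(1/\varepsilon)\log\log(1/\varepsilon))$ and is computable from its index in time $\mathrm{poly}(\log(n/\varepsilon))$.

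**Theorem 3 (optimal size at constant bias).** There is an absolute constant $\beta<1$ with the following property. A deterministic algorithm, given a finite abelian group $G$, outputs in time $\mathrm{poly}(\log|G|)$ a $\beta$-biased multiset of size $O(\log|G|)$.

We do not reach the exact bound $O(\log|G|/\varepsilon^2)$. Also, [AGHP] remains smaller for $\mathbb F_2^k$ when $k$ is below our overhead factor.

### 1.3 Ideas and credit

Wide replacement walks [BT, TS] keep auxiliary registers and refresh them by steps on an inner expander. Each step falls short of exact square-root cancellation by at least a constant factor. This is the spectral barrier that [CC] leaves open.

We use a time-dependent inner walk instead. At each fixed nonzero Fourier frequency of the register, all but a few of its steps are scaled Hadamard matrices, which lose nothing. The bound on the exceptional steps is the distance property of the linearized Reed–Solomon codes of Martínez-Peñas [MP].

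At frequency zero, the same randomness runs a recursively built walk. We join two such walks as in the zig-zag product [RVW]. This doubles the length at a small multiplicative cost, and only about $\log\log(1/\varepsilon)$ doublings are needed. When unrolled, the recursion reuses registers on a schedule like the Gray-code schedule of [CC].

Theorem 3 uses an outer code and a small inner set, in the spirit of [AIKPS]. The outer code is Spielman's [Sp], taken over $\mathbb Z$. We show that it is robust over every normed abelian group, using the $\ell_1$ argument of Berinde, Gilbert, Indyk, Karloff and Strauss [BGIKS].

### 1.4 Published results used

**(F1)** ([GG]; see [HLW, §8].) For every $a\ge1$ there are eight explicit affine permutations of $\mathbb Z_a^2$ whose average permutation matrix $A$ satisfies $\|A-\Pi\|\le5\sqrt2/8<1$. Here $\Pi$ is the orthogonal projection onto constant vectors.

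**(F2)** (Lossless expanders [CRVW].) There are constants $d\ge4$ and $0<\alpha\le1/4$ with the following property. For every power of two $n\ge4$, one can construct in time $\mathrm{poly}(n)$ a bipartite multigraph with $n$ left vertices of degree $d$ and $n/4$ right vertices. Every left set $X$ with $|X|\le\alpha n$ has at least $\frac78d|X|$ neighbours.

**(F3)** Smith normal forms, with their transformation matrices, are computable in deterministic polynomial time [KB]. The field $\mathbb F_{2^m}$ can be constructed in deterministic time $\mathrm{poly}(m)$ [Sh].

## 2. Proof of Theorem 2

Fix unitaries $f_1,\dots,f_n$ on a space $\mathcal H$ with $\|\mathbb E_if_i\|\le\beta$. They are used only in the analysis, and the construction does not depend on them. Constants in this section may depend on $\beta$. Decreasing $\varepsilon$ by a factor of at most 2, we assume that $1/\varepsilon$ is a power of two.

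### 2.1 Moves

A *move* on a finite set $\Omega$ consists of a permutation $\pi$ of $\Omega$ and a word $w(\omega)$, possibly empty, for each $\omega\in\Omega$. It acts on $\mathcal H\otimes\mathbb C^\Omega$ as the unitary
$$x\otimes|\omega\rangle\ \mapsto\ f_{w(\omega)}x\otimes|\pi(\omega)\rangle .$$
We use the same letter for a move and its unitary. Moves are closed under three operations.

* **Composition.** The move $(\pi,w)$ followed by $(\pi',w')$ has permutation $\pi'\pi$ and words $w'(\pi(\omega))\,w(\omega)$.
* **Extension.** A move on $\Omega$ is also a move on $\Omega\times Y$ that ignores $Y$.
* **Control.** If $U(y)$ is a move on $\Omega$ for each $y\in Y$, then $\sum_yU(y)\otimes|y\rangle\langle y|$ is a move on $\Omega\times Y$.

If $u\in\mathbb C^\Omega$ is the uniform unit vector, then every move $U=(\pi,w)$ satisfies
$$(I\otimes u)^*\,U\,(I\otimes u)=\mathbb E_{\omega}f_{w(\omega)}.\tag{1}$$

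**Lemma 4.** There are a constant $b\ge1$, a set $\Omega_0$ of size $O(n)$, and explicit moves $V(c)$ on $\Omega_0$, for $c\in\{0,1\}^b$, such that $\|\mathbb E_cV(c)\|\le1/2$. Their words have length $O(1)$.

*Proof.* Let $\mu=(1-\beta)/4$, $a=\lceil\sqrt{n/\mu}\rceil$ and $\Omega_0=\mathbb Z_a^2$. Label the elements of $\Omega_0$ cyclically by $1,\dots,n$. Let $\Phi$ be the move with the identity permutation whose word at $\omega$ is the label of $\omega$.

Fewer than $n\le\mu|\Omega_0|$ elements lie in an incomplete last round of labels. So, with $A$ and $\Pi$ from (F1), we have $\|\Pi\Phi\Pi\|\le\beta+\mu$.

Choose a constant $t$ with $\|A^t-\Pi\|\le\mu$. The identity
$$A^t\Phi A^t=\Pi\Phi\Pi+(A^t-\Pi)\Phi A^t+\Pi\Phi(A^t-\Pi)$$
gives $\|A^t\Phi A^t\|\le\beta+3\mu=1-\mu$. For $r=\lceil1/\mu\rceil$, the operator $(A^t\Phi A^t)^r$ therefore has norm at most $1/2$. It is an average of $8^{2tr}$ moves, so we take $b=6tr$. ∎

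### 2.2 Parameters and programs

Set
$$J=\max\{5,\lceil\log\log(1/\varepsilon)\rceil\},\qquad q=2^J.$$
Let $s$ be the least power of two with $s\ge2bJ$, and put
$$F=\mathbb F_{q^s},\qquad D=|F|=q^s .$$
Thus $s=O(J)$ and $\log D=O(J^2)$.

An element $z\in F^s$ is a string of $s\log D\ge 2bJ\log D$ bits. Let $V[z]$ be the product of the moves $V(c)$ over the first $2J\log D$ consecutive $b$-bit blocks $c$ of $z$. For uniform $z$ these blocks are independent, so
$$\|\mathbb E_zV[z]\|\le D^{-2J}.\tag{2}$$

A *program* $U$ of length $L$ on $\Omega$ is a family of moves $U_k(e)$ on $\Omega$, indexed by $1\le k\le L$ and $e\in F$. Put
$$\bar U_k=\mathbb E_{e\in F}U_k(e),\qquad\bar U=\bar U_L\cdots\bar U_1,\qquad\mathrm{loss}(U)=D^{L/2}\|\bar U\|.$$
We call $\bar U$ the *mean* of $U$. The program of length 0 has mean $I$ and loss 1. Our goal is a long program with small loss on a small set.

### 2.3 Linear maps with small total nullity

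For $\zeta=(\zeta_0,\dots,\zeta_m)\in F^{m+1}$ and $\gamma\in\mathbb F_q^*$, define an $\mathbb F_q$-linear map $F\to F$ by
$$A_{\gamma,\zeta}(y)=\sum_{i=0}^m\zeta_i\gamma^iy^{q^i}.$$
The next lemma is a case of the distance bound in [MP]. We include a proof.

**Lemma 5.** If $\zeta\ne0$, then $\sum_{\gamma\in\mathbb F_q^*}\dim_{\mathbb F_q}\ker A_{\gamma,\zeta}\le m$.

*Proof.* We induct on $m$. There is nothing to prove if all the kernels vanish, which includes the case $m=0$.

Otherwise, take $\gamma_0$ and $y_0\ne0$ with $A_{\gamma_0,\zeta}(y_0)=0$. Put $c=\gamma_0y_0^{q-1}$ and $T_\gamma(y)=\gamma y^q-cy$, so that $T_{\gamma_0}(y_0)=0$.

Define $\eta_m=0$ and $\eta_{i-1}=\zeta_i+\eta_ic^{q^i}$ for $i=m,\dots,0$. Let $\eta=(\eta_0,\dots,\eta_{m-1})$. Since $\gamma^q=\gamma$ for $\gamma\in\mathbb F_q^*$,
$$A_{\gamma,\eta}(T_\gamma(y))+\eta_{-1}y=\sum_{i=0}^m(\eta_{i-1}-\eta_ic^{q^i})\gamma^iy^{q^i}=A_{\gamma,\zeta}(y).$$
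Evaluating at $(\gamma_0,y_0)$ shows that $\eta_{-1}=0$. Hence $\eta\neq0$, and $A_{\gamma,\zeta}=A_{\gamma,\eta}\circ T_\gamma$ for every $\gamma$. Nullity is subadditive under composition, so by induction it suffices to show that $\sum_\gamma\dim\ker T_\gamma\le1$.

Each $T_\gamma$ has at most $q$ roots, so its kernel has dimension at most 1. A nonzero root $y$ satisfies $\gamma y^{q-1}=\gamma_0y_0^{q-1}$. Raising this to the power $1+q+\dots+q^{s-1}$ gives $\gamma^s=\gamma_0^s$. Since $s$ is a power of the characteristic, $\gamma=\gamma_0$. ∎

Let $\psi(x)=(-1)^{\mathrm{Tr}_{F/\mathbb F_2}(x)}$. For $\zeta\in F^s$, define a matrix indexed by $F\times F$ by
$$K_{\gamma,\zeta}(y',y)=D^{-1}\,\psi\big(y'A_{\gamma,\zeta}(y)\big).$$
By orthogonality of characters, the $(y_1,y_2)$ entry of $K_{\gamma,\zeta}^*K_{\gamma,\zeta}$ is $1/D$ if $y_1-y_2\in\ker A_{\gamma,\zeta}$, and is 0 otherwise. This matrix is block diagonal, with one constant block for each coset of the kernel. Therefore
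$$\|K_{\gamma,\zeta}\|^2=|\ker A_{\gamma,\zeta}|/D.$$
By Lemma 5 with $m=s-1$, for every $\zeta\ne0$ and all distinct $\gamma_1,\dots,\gamma_{L+1}\in\mathbb F_q^*$,
$$\prod_{k=1}^{L+1}\|K_{\gamma_k,\zeta}\|\le q^{(s-1)/2}D^{-(L+1)/2}\le D^{-L/2}.\tag{3}$$

### 2.4 Wrapping a program

Write $\Omega^+=\Omega\times F\times F^s$, with elements $(\omega,y,z)$. Let $P$ be the orthogonal projection of $\mathcal H\otimes\mathbb C^{\Omega^+}$ onto the vectors that are constant in $z$.

The following lemma is the main step. For the price of one extra symbol, it gives a bound off the range of $P$ that does not depend on the quality of the original program.

**Lemma 6.** From any program $U$ of length $L\le q-2$ on $\Omega$ one can build a program $U^+$ of length $L+1$ on $\Omega^+$ whose mean $M$ commutes with $P$ and satisfies
$$\|MP\|=\|\bar U\|,\qquad\|M(I-P)\|\le D^{-L/2}.$$

*Proof.* Fix distinct $\gamma_1,\dots,\gamma_{L+1}\in\mathbb F_q^*$, and put
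$$h_k(y,y')=\big(\gamma_k^i\,y^{q^i}\,y'\big)_{i=0}^{s-1}\in F^s .$$
For $e\in F$, let $R_k(e)$ be the move with empty words given by
$$(\omega,y,z)\mapsto(\omega,\ y+e,\ z+h_k(y,y+e)).$$
This is a permutation, since from the image one recovers first $y$ and then $z$.

For $k\le L$, let $C_k$ be the controlled move that applies $U_k(y)$ to the $\Omega$ coordinate. Here $y$ is the current value of the second coordinate. The move $C_k$ neither reads nor changes $z$. Define
$$U_k^+(e)=C_kR_k(e)\quad(k\le L),\qquad U_{L+1}^+(e)=R_{L+1}(e).$$
Writing $\bar R_k=\mathbb E_eR_k(e)$, we have
$$M=\bar R_{L+1}C_L\bar R_L\cdots C_1\bar R_1 .$$

Use the orthonormal Fourier basis $\phi_\zeta=D^{-s/2}\sum_z\psi(\zeta\cdot z)|z\rangle$, for $\zeta\in F^s$, on the last coordinate. Translating $z$ by $h$ multiplies $\phi_\zeta$ by $\psi(\zeta\cdot h)$. Moreover,
$$\zeta\cdot h_k(y,y')=y'A_{\gamma_k,\zeta}(y).$$
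For fixed $y$ and uniform $e$, the element $y'=y+e$ is uniform. Hence $\bar R_k$ preserves the subspace $\mathcal H\otimes\mathbb C^\Omega\otimes\mathbb C^F\otimes\phi_\zeta$, and acts there as $K_{\gamma_k,\zeta}$ on the factor $\mathbb C^F$. Each $C_k$ preserves the same subspace and is unitary on it.

So $M$ is block diagonal, with one block $M_\zeta$ for each $\zeta$. Since $P$ is the projection onto the block $\zeta=0$, it commutes with $M$.

For $\zeta\ne0$, submultiplicativity and (3) give $\|M_\zeta\|\le D^{-L/2}$.

For $\zeta=0$, every $K_{\gamma_k,0}$ equals the projection $\Pi_F$ onto constant vectors of $\mathbb C^F$. We have
$$(I\otimes\Pi_F)\,C_k\,(I\otimes\Pi_F)=\bar U_k\otimes\Pi_F.$$
It follows that $M_0=\bar U\otimes\Pi_F$, which has norm $\|\bar U\|$. ∎

### 2.5 Doubling the length

Running two programs one after the other may multiply their losses. The next lemma avoids this.

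**Lemma 7.** Suppose $\Omega$ has $\Omega_0$ as a Cartesian factor. Let $U$ and $U'$ be programs on $\Omega$ of lengths $L,L'\le q-2$. Suppose both have loss at most $\Lambda$, where $1\le\Lambda\le D^{2J}$. Then one can build a program on $\Omega^+$ of length $L+L'+2$ and loss at most $4D\Lambda$.

*Proof.* Let $Z$ be the controlled move on $\Omega^+$ that applies $V[z]$ to the $\Omega_0$ coordinate, where $z$ is the new last coordinate. On the range of $P$, the operator $PZP$ acts as $\mathbb E_zV[z]$. So (2) gives $\|PZP\|\le D^{-2J}$.

Run $U^+$, then $Z$, then $(U')^+$. The move $Z$ needs no new symbol, so we absorb it into the last step of $U^+$. The resulting program has length $L+L'+2$. Its mean is $M'ZM$, where $M$ and $M'$ are the means given by Lemma 6.

Put $P_0=P$ and $P_1=I-P$. Then
$$M'ZM=\sum_{i,j\in\{0,1\}}(M'P_i)(P_iZP_j)(P_jM).$$
In the term $i=j=0$, the middle factor has norm at most $D^{-2J}$. In the other three terms it has norm at most 1. Bounding the outer factors by Lemma 6 gives
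$$\|M'ZM\|\le D^{-(L+L')/2}\big(\Lambda^2D^{-2J}+2\Lambda+1\big)\le4\Lambda D^{-(L+L')/2}.$$
Multiplying by $D^{(L+L'+2)/2}$ proves the lemma. ∎

Let $\Omega_j=\Omega_0\times(F\times F^s)^j$, so that $\Omega_j=\Omega_{j-1}^+$.

**Lemma 8.** For all $0\le j\le J$ and $0\le L\le2^{j+1}-2$, one can build a program of length $L$ on $\Omega_j$ with loss at most $D^{2j}$.

*Proof.* We induct on $j$. For $j=0$, use the program of length 0.

Let $j\ge1$. If $L\le1$, identity moves give loss at most $\sqrt D$. Otherwise write $L=L_1+L_2+2$ with $0\le L_1,L_2\le2^j-2\le q-2$. Apply Lemma 7, with $\Lambda=D^{2j-2}$, to the programs of lengths $L_1$ and $L_2$ on $\Omega_{j-1}$. The new loss is at most $4D\cdot D^{2j-2}\le D^{2j}$. ∎

### 2.6 The multiset of words

Take
$$L=4J+\left\lceil\frac{2\log(1/\varepsilon)}{\log D}\right\rceil .$$
Since $\log D\ge2$, $\log(1/\varepsilon)\le2^J$ and $J\ge5$, we have $L\le4J+2^J\le2^{J+1}-2$. Let $U$ be the program of length $L$ on $\Omega_J$ from Lemma 8.

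For each $\omega\in\Omega_J$ and each $(e_1,\dots,e_L)\in F^L$, put into $W$ the word of the move $U_L(e_L)\cdots U_1(e_1)$ at $\omega$.

**Norm.** Averaging (1) over $e_1,\dots,e_L$ gives
$$\|\mathbb E_{w\in W}f_w\|\le\|\bar U\|\le D^{2J-L/2}\le\varepsilon .$$

**Size.** Since $D^L\le D^{4J+1}\varepsilon^{-2}$,
$$|W|=|\Omega_0|\,D^{(s+1)J+L}\le O(n)\,\varepsilon^{-2}D^{(s+5)J+1}=n\,\varepsilon^{-2}\,2^{O(J^4)}.$$

**Word length.** Only the moves $Z$ emit letters. Each use of Lemma 7 adds one such move and adds 2 to the length. So a run contains at most $L/2$ of them, and each emits $O(J\log D)$ letters. The total is $O(J^4+J\log(1/\varepsilon))=O(J\log(1/\varepsilon))$.

**Time.** Construct $F$ by (F3). Find its subfield $\mathbb F_q$ as the kernel of the $\mathbb F_2$-linear map $y\mapsto y^q-y$. A step at level $j$ consists of field arithmetic, at most one step at level $j-1$, and at most one move $V[z]$. So each word is computable from its index $(\omega,e_1,\dots,e_L)$ in time $\mathrm{poly}(\log(n/\varepsilon))$. Finally, $2^{O(J^4)}\le\mathrm{poly}(1/\varepsilon)$, so all of $W$ is listed in time $\mathrm{poly}(n/\varepsilon)$.

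This proves Theorem 2. ∎

## 3. Proof of Theorem 3

The notation of this section is independent of Section 2. We write characters additively, as homomorphisms to $\mathbb T=\mathbb R/\mathbb Z$. Let $\|\theta\|_{\mathbb T}$ be the distance from $\theta$ to the nearest integer.

### 3.1 An integer code that is robust over every normed group

A *normed group* is an abelian group $\Gamma$ with a function $|\cdot|:\Gamma\to[0,\infty)$ such that $|0|=0$, $|-x|=|x|$ and $|x+y|\le|x|+|y|$. For $x\in\Gamma^n$ put $\|x\|_1=\sum_i|x_i|$. Integer matrices act on such vectors in the usual way. Let $d$ and $\alpha$ be as in (F2).

**Lemma 9.** For every power of two $n$, one can compute in time $\mathrm{poly}(n)$ a matrix $E_n\in\mathbb Z^{4n\times n}$ with the following property. Let $\Gamma$ be a normed group, $x\in\Gamma^n$ and $\tau>0$. If at most $\alpha n$ coordinates of $E_nx$ have norm greater than $\tau$, then $\|x\|_1\le n^3\tau$.

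*Proof.* For $n\ge4$, take the graph from (F2). Split each right vertex into as few vertices of degree at most $4d$ as possible. This does not decrease expansion, and it leaves at most $n/4+nd/(4d)=n/2$ right vertices. Pad with isolated vertices to exactly $n/2$. Let $B_n\in\mathbb Z^{(n/2)\times n}$ be the matrix of edge multiplicities.

For $n\le2$, put $E_nx=(x,x,x,x)$. Here $\alpha n<1$, so the hypothesis gives $\|x\|_1\le n\tau$. For $n\ge4$, put
$$E_nx=(x,\ v,\ B_{2n}v),\qquad\text{where } v=E_{n/2}B_nx .$$
The three parts have lengths $n$, $2n$ and $n$. The maximum row sum grows by at most a factor $(4d)^2$ per level, so $E_n$ is computable in polynomial time. We prove the property by induction, in two steps.

**Step 1: $B_nx$ is small.** Let $X=\{i:|v_i|>\tau\}$ and $X'=\{i:|v_i|>4d\tau\}$. Then $X'\subseteq X$ and $|X|\le\alpha n$.

Work in the graph of $B_{2n}$, and write $N(X)$ for the set of neighbours of $X$. A right vertex that receives $j\ge2$ edges from $X$ contributes $j-1\ge j/2$ to the quantity $d|X|-|N(X)|$, which is at most $d|X|/8$. So at most $d|X|/4$ edges from $X$ share their right endpoint with another edge from $X$.

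Suppose $|X'|>\alpha n/2$. Then at least
$$d|X'|-d|X|/4>d\alpha n/4\ge\alpha n$$
right vertices receive exactly one edge from $X$, with that edge coming from $X'$. At each of them, $B_{2n}v$ has norm greater than $4d\tau-(4d-1)\tau=\tau$. This contradicts the hypothesis.

Hence $|X'|\le\alpha n/2$. The induction hypothesis, with threshold $4d\tau$, gives
$$\|B_nx\|_1\le(n/2)^3\cdot4d\tau=\tfrac12dn^3\tau.\tag{4}$$

**Step 2: $x$ is small.** Let $Y=\{i:|x_i|>\tau\}$, so that $|Y|\le\alpha n$. Put $\sigma=\sum_{i\in Y}|x_i|$.

In the graph of $B_n$, give each edge leaving $i$ the weight $|x_i|$. List the vertices of $Y$ by decreasing $|x_i|$, and list their edges in that order. Call such an edge *late* if an earlier one has the same right endpoint, and *first* otherwise.

By expansion, the first $j$ vertices of $Y$ have at most $dj/8$ late edges, for every $j$. The weights are nonincreasing, so summation by parts shows that the late edges have total weight at most $d\sigma/8$. The first edges therefore have total weight at least $7d\sigma/8$. Edges from outside $Y$ have total weight at most $dn\tau$.

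Each right vertex has at most one first edge. Applying the triangle inequality at each right vertex gives
$$\|B_nx\|_1\ge\tfrac78d\sigma-\tfrac18d\sigma-dn\tau .$$
Together with (4), this yields $\sigma\le(\frac23n^3+\frac43n)\tau$. Since $n\ge4$,
$$\|x\|_1\le\sigma+n\tau\le\big(\tfrac23n^3+\tfrac73n\big)\tau\le n^3\tau.\qquad∎$$

### 3.2 A small inner set

Let $H$ be a finite abelian group and let $\Gamma_H=\mathrm{Hom}(\mathbb Z\times H,\mathbb T)$. An element $\xi\in\Gamma_H$ is a pair $(\theta,\eta)$, with $\theta\in\mathbb T$ and $\eta\in\mathrm{Hom}(H,\mathbb T)$, acting by $\xi(t,h)=t\theta+\eta(h)$. We make $\Gamma_H$ a normed group by setting
$$|\xi|=\|\theta\|_{\mathbb T}+\mathbf 1[\eta\ne0].$$

**Lemma 10.** Given $H$ and an integer $Q\ge2$, one can compute in time $\mathrm{poly}(Q|H|)$ a multiset $T\subseteq\mathbb Z\times H$ of size $O(\log(Q|H|))$ with the following property. If $|\xi|\ge1/Q$, then $\|\xi(p)\|_{\mathbb T}\ge1/12$ for at least $|T|/16$ of the points $p\in T$.

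*Proof.* We use the standard method of pessimistic estimators. Define
$$\mathcal X=\{0,\dots,4Q-1\}\times H,\qquad\mathcal N=\{(\theta,\eta)\in\Gamma_H:\ 48Q\theta=0,\ |(\theta,\eta)|\ge1/(2Q)\}.$$
Say that $p\in\mathcal X$ *hits* $\xi$ if $\|\xi(p)\|_{\mathbb T}\ge1/6$.

For $\xi\in\mathcal N$ we have $|\mathbb E_{p\in\mathcal X}e^{2\pi i\xi(p)}|\le1/4$. Indeed, the average vanishes if $\eta\ne0$. Otherwise, summing a geometric series bounds it by $1/(8Q\|\theta\|_{\mathbb T})\le1/4$. If a fraction $\rho$ of $\mathcal X$ hits $\xi$, taking real parts gives $(1-\rho)/2-\rho\le1/4$. So $\rho\ge1/6$.

Choose points of $\mathcal X$ one at a time, each minimizing the potential
$$\sum_{\xi\in\mathcal N}2^{-\mathrm{hits}(\xi)},$$
where $\mathrm{hits}(\xi)$ counts the chosen points that hit $\xi$. A uniformly random point multiplies the potential by at most $11/12$ in expectation, so the best point does at least as well.

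Stop after $m=16\lceil\log(48Q|H|)\rceil$ points. Since $(11/12)^8<1/2$, the potential is then at most $48Q|H|\cdot2^{-m/8}\le2^{-m/16}$. So every $\xi\in\mathcal N$ is hit at least $m/16$ times.

Finally, let $\xi=(\theta,\eta)$ satisfy $|\xi|\ge1/Q$. Rounding $\theta$ to the nearest multiple of $1/(48Q)$ gives an element of $\mathcal N$. The rounding changes each value $\xi(p)$, for $p\in\mathcal X$, by at most $1/12$. ∎

### 3.3 Covering $G$ by small pieces

Put $\ell=\max\{2,\lceil\log|G|\rceil\}$, $u=\lceil\log\ell\rceil$ and $R=2^u$. Let $n$ be the least power of two with $n\ge\ell/u$. Then
$$|G|\le R^n,\qquad R\le2\ell,\qquad nu\le2\ell .$$

**Lemma 11.** In time $\mathrm{poly}(\ell)$ one can compute an abelian group $H$ with $|H|\le R$, and homomorphisms $\Phi_1,\dots,\Phi_{2n}:\mathbb Z\times H\to G$, with the following property. For every nonzero $\chi\in\mathrm{Hom}(G,\mathbb T)$, some $a$ satisfies $|\chi\circ\Phi_a|\ge1/(2R)$.

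*Proof.* By (F3), compute a decomposition $G=\bigoplus_{i=1}^k\langle e_i\rangle$ in which $e_i$ has order $N_i$ and $N_{i+1}$ divides $N_i$. For $i>k$, put $e_i=0$ and $N_i=1$. We treat the first $n$ factors and the remaining factors separately.

List the elements $R^je_i$ for $1\le i\le n$ and $0\le j<\lceil\log_RN_i\rceil$. There are at most $n+\log_R|G|\le2n$ of them. Pad the list with zeros to obtain $g_1,\dots,g_{2n}$.

Let $H=\prod_{j\ge1}\mathbb Z_{N_{jn}}$, a product with finitely many nontrivial factors. Since $N_{jn}^n\le\prod_{(j-1)n<i\le jn}N_i$, we have $|H|^n\le|G|$. Hence $|H|\le R$.

For $1\le a\le n$, define $\varphi_a:H\to G$ by
$$\varphi_a(h)=\sum_{j\ge1}h_j\,e_{jn+a}.$$
This is well defined because $N_{jn+a}$ divides $N_{jn}$. For $a>n$, put $\varphi_a=0$. Set $\Phi_a(t,h)=tg_a+\varphi_a(h)$.

Let $\chi\neq0$, and choose $i$ with $\chi(e_i)\ne0$. If $i>n$, then $e_i$ lies in the image of some $\varphi_a$, and so $|\chi\circ\Phi_a|\ge1$.

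If $i\le n$, put $\delta=\|\chi(e_i)\|_{\mathbb T}\in[1/N_i,1/2]$. Let $j\ge0$ be least with $R^j\delta\ge1/(2R)$. Since $\delta\ge1/N_i$, we have $j<\lceil\log_RN_i\rceil$, so $R^je_i=g_a$ for some $a$. Also $R^j\delta\le1/2$: this is clear if $j=0$, and follows from minimality otherwise. Therefore
$$|\chi\circ\Phi_a|\ge\|\chi(g_a)\|_{\mathbb T}=R^j\delta\ge1/(2R).\qquad∎$$

### 3.4 The constant-bias set

Take $H$ and the maps $\Phi_a$ from Lemma 11. Take $E=E_{2n}$ from Lemma 9. Take $T$ from Lemma 10 with $Q=4R(2n)^3$. Define
$$\Psi_i=\sum_{a=1}^{2n}E_{ia}\Phi_a\quad(1\le i\le8n),\qquad S_0=\{\Psi_i(p):\ 1\le i\le8n,\ p\in T\},$$
where $S_0$ is a multiset.

We have $Q|H|=\mathrm{poly}(\ell)$. So the construction takes time $\mathrm{poly}(\ell)$, and $|T|=O(u)$. Hence $|S_0|=O(nu)=O(\log|G|)$.

Let $\chi\ne0$, and put $x=(\chi\circ\Phi_a)_{a}\in\Gamma_H^{2n}$. By Lemma 11,
$$\|x\|_1\ge\frac1{2R}>\frac{(2n)^3}{Q}.$$
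By Lemma 9 with $\tau=1/Q$, more than $2\alpha n$ of the $8n$ coordinates $(Ex)_i=\chi\circ\Psi_i$ have norm greater than $1/Q$. Apply Lemma 10 to each of them. It follows that at least an $\alpha/64$ fraction of the elements $g\in S_0$ satisfy $\|\chi(g)\|_{\mathbb T}\ge1/12$. Since $1-\cos(\pi/6)>1/8$,
$$\mathbb E_{g\in S_0}\cos(2\pi\chi(g))\le1-\alpha/512 .$$

Let $S_1$ consist of $S_0$, $-S_0$, and $2|S_0|$ copies of $0$. Then
$$\mathbb E_{g\in S_1}e^{2\pi i\chi(g)}=\tfrac12+\tfrac12\,\mathbb E_{g\in S_0}\cos(2\pi\chi(g))\in[0,\ 1-\alpha/1024].$$
This proves Theorem 3 with $\beta=1-\alpha/1024$. ∎

## 4. Proof of Theorem 1, and consequences

*Proof of Theorem 1.* Let $g_1,\dots,g_m$ be the multiset from Theorem 3, so that $m=O(\log|G|)$. Let $W$ be the multiset of words over $[m]$ from Theorem 2. Put
$$S=\{g_{w_1}+\dots+g_{w_t}:\ w_1\cdots w_t\in W\}.$$
For a nontrivial character $\chi:G\to\mathbb C^*$, apply Theorem 2 to the $1\times1$ unitaries $f_i=\chi(g_i)$. This gives $|\mathbb E_{g\in S}\chi(g)|\le\varepsilon$.

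Adjoining $-S$ doubles the size and replaces each character average by its real part. The result is symmetric and $\varepsilon$-biased. Its size and the running time are as claimed. ∎

**Corollary 12 (binary codes).** For all $k$ and $\varepsilon$, one can construct in time $\mathrm{poly}(k/\varepsilon)$ a binary linear code of dimension $k$ and rate at least
$$\varepsilon^2\,2^{-O((\log\log(1/\varepsilon))^4)}$$
in which every nonzero codeword has relative weight in $[\frac{1-\varepsilon}2,\frac{1+\varepsilon}2]$.

*Proof.* Take $S\subseteq\mathbb F_2^k$ from Theorem 1, and encode $x$ as $(\langle x,g\rangle)_{g\in S}$. ∎

**Corollary 13 (arbitrary finite groups).** Fix $\beta<1$. Let $S$ be a symmetric multiset in any finite group $G$, and suppose that $\mathrm{Cay}(G,S)$ has two-sided spectral gap at least $1-\beta$. Using $\mathrm{poly}(|S|/\varepsilon)$ time and group operations, one can compute a symmetric multiset $S'$ with
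$$|S'|\le|S|\,\varepsilon^{-2}\,2^{O_\beta((\log\log(1/\varepsilon))^4)}$$
such that $\mathrm{Cay}(G,S')$ has two-sided spectral gap at least $1-\varepsilon$.

*Proof.* Evaluate the words of Theorem 2 on $S=\{g_1,\dots,g_n\}$, and adjoin the inverses. For each nontrivial irreducible unitary representation $\rho$, apply Theorem 2 with $f_i=\rho(g_i)$. Adjoining the inverses replaces the average by its Hermitian part, which does not increase the norm. ∎
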